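# Delocalization transition for two Coulomb electrons in a 2D Anderson insulator with magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Coulomb repulsion can delocalize two electrons in a two-dimensional (2D) random potential in which every one-electron state is exponentially localized. The electrons move on a square lattice with a checkerboard potential and a uniform magnetic field, which may be arbitrarily weak. The mean square displacement of the pair diverges in the plane. Along a boundary the pair has absolutely continuous spectrum and moves ballistically. At stronger disorder it is localized again.

---

Scaling theory [1] predicts that any disorder localizes noninteracting electrons in 2D, and a proof of pure point spectrum for the 2D Anderson model has recently been announced [2]. Whether interaction can overcome this localization has been debated since the experiments of Kravchenko *et al.* [3]. The smallest system in which the question can be asked consists of two electrons.

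A short range interaction can carry a pair beyond the one-electron localization length $l_1$ [4]. Shepelyansky [5] argued that the Coulomb interaction produces a transition similar to the Anderson transition in 3D. Level statistics in small systems supported this picture [5,6], also in a magnetic field [7]. However, the estimate of Ref. [5] gives a pair localization length which is exponentially large but finite. Other numerical work indicated a crossover for the Coulomb interaction and no transition for a contact interaction [8]. Rigorous results for particles in a random potential have established the persistence of localization, for interactions of finite range or fast decay [9].

Here we prove that the pair localization length can be infinite. We add two one-body terms to the model of Ref. [5], a uniform magnetic field and a checkerboard potential. The interaction remains the unscreened $U/r$, and the disorder remains independent from site to site.

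Several ingredients are known separately. Interaction can release particles from flat band cages [10], and bound pairs can form topological bands which single particles lack [11]. A resonance condition generates a Lieb lattice in the configuration space of Rydberg arrays [12]. A nonzero Chern number obstructs the localization of one particle in the bulk [13,14] and at an edge [15]. To our knowledge, pair delocalization has not previously been proved in a random model whose one-particle spectrum is completely localized.

Let $A$ and $B$ be the even and odd sublattices of $\mathbb Z^2$. The one-electron Hamiltonian is

$$h=k+\Delta\,1_B+V,\qquad k(x,y)=e^{i\varphi\,x\wedge y/2}\quad(|x-y|=1).\tag{1}$$

Here $x\wedge y=x_1y_2-x_2y_1$, the hopping is the unit of energy, and $\varphi$ is the flux per plaquette. The disorder is $V_x=W\omega_x$, where the $\omega_x$ are independent with a common bounded density $\rho$ on $[-\frac12,\frac12]$. This includes the uniform distribution of Ref. [5]. As there, we take the triplet sector, so that

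$$H=h\otimes1+1\otimes h+\frac{U}{|x-y|}-(\Delta+U)\tag{2}$$

acts on antisymmetric functions. The constant only fixes the zero of energy. Restrictions to $\Lambda\subset\mathbb Z^2$ are denoted by $h_\Lambda$ and $H_\Lambda$, and $H^+$ is the restriction to the half-plane $x_2\ge0$.

The basis states are labelled by configurations $X=\{x,y\}$. We write $H=K+D+V$, where $K$ is the hopping, $D$ is the nonrandom diagonal part, and $V(X)=V_x+V_y$. Then $\|K\|\le8$ and $\|V\|\le W$. The distance $d(X,Y)$ is the smallest total number of lattice steps which moves the two points of $X$ to those of $Y$. We assume throughout that

$$U\ge800,\qquad 0<W\le \frac U{100},\qquad|\delta|\le \frac U{100},\qquad\text{where }\ \delta=\Delta-\Big(1-\frac1{\sqrt2}\Big)U.\tag{3}$$

Two kinds of configurations will be called *resonant*. A *bond* has the electrons on neighboring sites, and $D=0$. A *diagonal* has them on the two $B$ corners of a plaquette, and $D=\delta$. The remaining possibilities are $AA$ at distance at least $\sqrt2$, $AB$ at distance at least $\sqrt5$, and $BB$ at distance at least $2$. All of them have $D\le-0.19\,U$.

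This suggests the mechanism. A single electron must pay the energy $\Delta$ to hop, so its effective hopping is of order $1/U$ and a disorder $W\gg1/U$ localizes it. A pair passes from a bond to a diagonal at almost no cost, since the Coulomb energy released pays for $\Delta$. For $1/U\ll W\ll1$ the disorder is therefore strong for one electron and weak for two. The magnetic field turns this difference into true delocalization.

To state the result, let $J=(-U/20,U/20)$. The resonant configurations form six orbits under translations by $A$. Let $\mathcal C_0$ be a set of representatives whose lower electron lies on the row $x_2=0$. For real $\chi\in C_c^\infty(J)$, the spreading of the pair in the plane is measured by

$$\mathcal M_p(T)=\frac1T\int_0^T\!dt\;\mathbb E\sum_{X\in\mathcal C_0}\sum_Y d(X,Y)^p\,\big|\langle Y|e^{-itH}\chi(H)|X\rangle\big|^2 .\tag{4}$$

**Theorem.** *Let $\varphi\notin\frac\pi4\mathbb Z$ and assume (3). There are constants $c,C>0$, depending only on $\varphi$ and $\rho$, with the following properties.*

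*(A) Let $W\ge C/U$. In the plane and in the half-plane, $h$ almost surely has pure point spectrum at all energies, and*
$$\mathbb E\sup_t|\langle x|e^{-ith}|y\rangle|\le \mathrm{const}\cdot e^{-|x-y|/l_1},\qquad l_1\le C/\ln(WU).$$

*(B) Let $C/U\le W\le c/(1+|\delta|)$. There is a nonrandom energy $E_c\in J$ such that, whenever $\chi=1$ near $E_c$,*
$$\lim_{T\to\infty}\mathcal M_2(T)=\infty,\qquad\limsup_{T\to\infty}T^{-\gamma}\mathcal M_p(T)=\infty\quad(p>2,\ \gamma<p/2-1).$$

*(C) In the same range there is a nonrandom interval $I_0\subset J$, of length at least $c/(1+|\delta|)$, which lies in the absolutely continuous spectrum of $H^+$ for every realization of the disorder. If $\psi$ has a nonzero absolutely continuous component in $I_0$, there are $v,w>0$ such that, for all large $T$, the probability of $|x_1+y_1|>vT$ in the state $e^{-itH^+}\psi$, averaged over $t\in[0,T]$, is at least $w$.*

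*(D) Let $W\ge C$. Then $\sup_{T\ge1}\mathcal M_p(T)<\infty$ for all $p>0$ and all $\chi$, and $H$ almost surely has pure point spectrum in $J$.*

By (A), two electrons with the same $h$ and no interaction are localized at all energies. The transport in (B) and (C) is thus caused by the Coulomb term. At $\delta=0$ and large $U$, statements (B) and (D) give a transition of the pair at $W$ of order one, with single electrons localized on both sides. No exact tuning is needed, since the range in (B) is nonempty for all $|\delta|$ up to a fixed fraction of $U$.

In the proofs, $C$ denotes constants which may change from line to line. We use the standard spectral averaging bounds [16,17]. Suppose that $V_u$ enters a Hamiltonian as $V_uN_u$, with $N_u$ a projection, and let $G$ be the resolvent at $\operatorname{Im}z>0$. If $\xi,\zeta\in\operatorname{Ran}N_u$ do not depend on $V_u$ and $\|\xi\|=1$, then the average $\mathbb E_u$ over $V_u$ obeys

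$$\mathbb E_u\operatorname{Im}\langle\xi|G|\xi\rangle\le \frac CW,\qquad\mathbb E_u|\langle\xi|G|\zeta\rangle|^{1/2}\le C\Big(\frac{\|\zeta\|}W\Big)^{1/2}.\tag{5}$$

For two fermions, $N_u$ is the projection onto the configurations containing the site $u$.

We begin with (A). Let $g_\Lambda=(h_\Lambda-z)^{-1}$ with $\operatorname{Re}z\le\Delta/2$. The other case follows by exchanging the sublattices. For $x\in A$ and $b\in B$, both different from $y$,

$$g_\Lambda(x,y)=-g_\Lambda(x,x)\sum_{b'}k(x,b')\,g_{\Lambda\setminus x}(b',y),\qquad g_\Lambda(b,y)=-\frac{\sum_{x'}k(b,x')\,g_\Lambda(x',y)}{\Delta+V_b-z}.\tag{6}$$

The denominator has modulus at least $U/10$, and $g_{\Lambda\setminus x}$ does not depend on $V_x$. Let $F_n$ be the supremum of $\mathbb E|g_\Lambda(x,y)|^{1/2}$ over all $\Lambda$, $x\in A$ and $y$ with $|x-y|_1\ge n$. Inserting the second identity into the first and using (5) gives
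$$F_n\le C(WU)^{-1/2}F_{n-2}\qquad(n\ge2).$$
The a priori bound of Ref. [16] gives $F_0\le CW^{-1/2}$, and the second identity in (6) covers the sites of $B$. Hence
$$\mathbb E|g_\Lambda(x,y)|^{1/2}\le\mathrm{const}\cdot(C/WU)^{|x-y|_1/4}$$
uniformly in $\Lambda$ and $z$. For independent potentials with bounded densities, such a bound implies pure point spectrum and exponential decay of $\mathbb E\sup_t|\langle x|e^{-ith}|y\rangle|$, at a proportional rate [16]. This proves (A).

We turn to the pair. Let $R$ be the projection onto the resonant configurations, and put $H_\perp=R^\perp HR^\perp$. By (3), $H_\perp\le-0.17\,U$, while $\|RHR\|\le0.03\,U$. For $\operatorname{Re}z\in J$ the diagonal part of $H_\perp-z$ has modulus at least $U/10$. Expanding in the hopping therefore gives

$$\|(H_\perp-z)^{-1}\|\le\frac{10}U,\qquad|\langle X|(H_\perp-z)^{-1}|Y\rangle|\le\frac{20}U\Big(\frac{80}U\Big)^{d(X,Y)}.\tag{7}$$

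These bounds hold for every $\Lambda$. They contain the entire long range part of the Coulomb interaction.

The clean resonant block $H_0=R(K+D)R$ can be analyzed exactly. Let $e_1,\dots,e_4$ be the unit lattice vectors in cyclic order. For $a\in A$ put
$$\beta_j=k(a+e_j,a)\,|a+e_j\rangle,\qquad\pi_j(a)=\beta_j\wedge\beta_{j+1}.$$
The states $|a\rangle\wedge\beta_j$ form an orthonormal basis of the bonds, and the $\pi_j(a)$ are diagonals. Since $k|a\rangle=\sum_i\beta_i$, we have

$$H_0=\begin{pmatrix}\delta&Q\\Q^*&0\end{pmatrix},\qquad Q\big(|a\rangle\wedge\beta_j\big)=\pi_{j-1}(a)-\pi_j(a),\tag{8}$$

where the first component consists of the diagonals. Each plaquette has two $A$ corners, so

$$QQ^*=4-\sum_{a\in A}\Big(|\pi_1(a)+\pi_3(a)\rangle\langle\pi_2(a)+\pi_4(a)|+\text{h.c.}\Big).$$

The states $\pi_1(a)$ and $\pi_2(a)$ are orthonormal bases for the two orientations of a diagonal. We identify each family with the standard basis of $\ell^2(A)$. Multiplying the four hopping phases involved gives
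$$\pi_{j+2}(a)=-e^{i\varphi\,a'\wedge a}\,\pi_j(a'),\qquad a'=a-e_j-e_{j+1}.$$
For $j=1,2$, define unitaries on $\ell^2(A)$ by $S_j|a\rangle=-e^{i\varphi\,a'\wedge a}|a'\rangle$. Then

$$QQ^*=4-\begin{pmatrix}0&L\\L^*&0\end{pmatrix},\qquad L=(1+S_1)(1+S_2)^*,\qquad S_1S_2=e^{i\Phi}S_2S_1,\quad\Phi=4\varphi .\tag{9}$$

The flux $\Phi$ is that of a double charge through a cell of $A$. By assumption $\Phi\notin\pi\mathbb Z$.

We claim that the spectrum of $M=L^*L$ has a gap. Let $\tau$ be the trace per cell of $A$. It vanishes on $S_1^mS_2^n$ unless $m=n=0$, which gives
$$\tau(M)=4,\qquad\tau(M^2)=32+4\cos\Phi .$$
The density of states $\nu$ of $M$ thus has variance at least $12$. If the spectrum were an interval, its length would satisfy $\ell\ge4\sqrt3$. We exclude this separately for rational and irrational flux.

Let $\Phi/2\pi$ be rational, with denominator $q\ge3$. The spectrum is the union of the spectra in the $q$-dimensional irreducible representations of $S_1,S_2$. For $m<q$, only the constant monomial contributes to $\operatorname{tr}M^m$. Hence all coefficients of $\det(\lambda-M)$ except the last are independent of the representation, as in Chambers' relation [18]. Also $|\det(1+S_j)|\le2$, so $\det M\in[0,16]$. A fixed monic polynomial of degree $q$ is therefore bounded by $8$ in modulus on the spectrum. Chebyshev's inequality gives $2(\ell/4)^q\le8$. Thus $\ell\le4^{4/3}<4\sqrt3$, a contradiction.

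Let $\Phi/2\pi$ be irrational, and reduce $\Phi$ to $(-\pi,\pi)$. Represent $S_2$ as a shift and $S_1$ as multiplication by $e^{i(\theta+n\Phi)}$. Then $M$ is a Jacobi matrix with off-diagonal entries $b_n=2+2\cos(\theta+n\Phi)$ and diagonal entries $b_n+b_{n+1}$. The operator $(M-4)/(2\cos\frac\Phi2)$ is the extended Harper operator with
$$\lambda_1=\lambda_3=\lambda_2/2,\qquad\lambda_2=1/\cos(\Phi/2).$$
By Theorem 1.1 of Ref. [19], its Lyapunov exponent vanishes on the spectrum for every irrational frequency when $\lambda_1+\lambda_3\le\lambda_2$ and $\lambda_2\ge1$. The average of $\ln b_n$ is zero, so the Thouless formula gives $\int\ln|\lambda-\lambda'|\,d\nu(\lambda')=0$ on the spectrum. Integrating against the arcsine law of the interval gives $\ln(\ell/4)=0$. This is again a contradiction, and the claim is proved.

Let $(\lambda_-,\lambda_+)$ be a gap of $M$ with both endpoints in the spectrum. Apart from $0$, the spectrum of $H_0$ is contained in the set of values $\delta/2\pm\sqrt{\delta^2/4+\mu}$ with $\mu\in\sigma(QQ^*)$. By (9), the upper branch has a gap between $\mu=4+\sqrt{\lambda_-}$ and $\mu=4+\sqrt{\lambda_+}$. We write this gap of $H_0$ as
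$$(E_0-2\kappa,\;E_0+2\kappa),\qquad\kappa\ge\frac{c(\varphi)}{1+|\delta|}.$$
Let $P^0$ be the spectral projection of $H_0$ above the gap. The polar decompositions of $Q$ and $L$ show that

$$\tau(P^0)=\nu\big([\lambda_+,\infty)\big)\in(0,1).\tag{10}$$

We now define the Chern number. Use $(2,0)$ and $(1,1)$ as a basis of $A$, and translate $\mathcal C_0$ by magnetic translations. This identifies $\operatorname{Ran}R$ with $\ell^2(\mathbb Z^2;\mathbb C^6)$, with cell index $n=(n_1,n_2)$. The resonant configurations of the half-plane are exactly those with $n_2\ge0$. For a random operator $O$ on this space which is covariant under magnetic translations, put $\nabla_jO=i[n_j,O]$ and

$$\tau(O)=\mathbb E\sum_{X\in\mathcal C_0}\langle X|O|X\rangle,\qquad\|O\|_{(p)}^2=\mathbb E\sum_{X\in\mathcal C_0}\sum_Y(1+|n(Y)|)^p\,|\langle Y|O|X\rangle|^2 .$$

For a projection let $\mathrm{Ch}(P)=2\pi i\,\tau(P[\nabla_1P,\nabla_2P])$. We need two published facts.

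(i) If $\|P\|_{(2)}<\infty$, then $\mathrm{Ch}(P)$ is an integer. It is constant along any family of such projections which is continuous in $\|\cdot\|_{(2)}$ [13].

(ii) For a gap projection of a nonrandom covariant operator of finite range, $\tau(P)$ differs by an integer from $\pm\Phi\,\mathrm{Ch}(P)/2\pi$. This is the gap labelling theorem [20].

By (10) and (ii), $\mathrm{Ch}(P^0)\ne0$.

Next we restore the disorder and the nonresonant configurations. For $0\le s\le1$ let

$$H_s=(H_0+sRVR)\oplus H_\perp+s\,(RKR^\perp+R^\perp KR),\qquad H_1=H.\tag{11}$$

Put $I_0=(E_0-\kappa,E_0+\kappa)$. For $E\in I_0$, (7) shows that the Schur complement of $H_s-E$ on $\operatorname{Ran}R$ differs from $H_0-E$ by at most $W+640/U$. In the range of (B), with suitable $c$ and $C$, this is less than $\kappa$. Hence $I_0$ is free of spectrum of $H_s$, for all $s$ and all realizations. Until the end of the proof of (C), constants may depend on all parameters of the model.

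The spectrum of $H_s$ lies in $(-\infty,-0.16\,U]\cup[-0.04\,U,0.04\,U]$. Let $\Pi_s$ be the projection onto the second part. The Riesz formula on the circle $|z|=U/10$ gives $\|\Pi_s-R\|\le1/2$. With $\Xi_s=(R\Pi_sR)^{-1/2}$, the operator $\Pi_sR\,\Xi_s$ is therefore an isometry from $\operatorname{Ran}R$ onto $\operatorname{Ran}\Pi_s$. Pulling $H_s$ back by it gives a covariant operator $\tilde H_s$ on $\ell^2(\mathbb Z^2;\mathbb C^6)$ such that

$$f(\tilde H_s)=\Xi_s\,Rf(H_s)R\,\Xi_s\qquad(\operatorname{supp}f\subset J).\tag{12}$$

By the Combes–Thomas estimate, the kernels of $\Pi_s$, $\Xi_s$, $\tilde H_s$ and $1(\tilde H_s>E_0)$ decay exponentially, uniformly in $s$ and $\omega$. The last operator is norm continuous in $s$, and hence continuous in $\|\cdot\|_{(2)}$. At $s=0$ it equals $P^0$.

Write $\tilde H=\tilde H_1$ and $P_E=1(\tilde H>E)$. Then $\mathrm{Ch}(P_{E_0})\ne0$ by (i), whereas $P_E=0$ for $E>0.04\,U$. Using (i) again, we conclude:

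$$\text{there is } E_c\in J \text{ in no neighborhood of which } E\mapsto P_E \text{ is finite and continuous in } \|\cdot\|_{(2)}.\tag{13}$$

To prove (B) we show, in the spirit of Refs. [13,14], that slow spreading contradicts (13). Let $\chi=1$ on an open interval $I\ni E_c$. Formula (12), the decay of $\Xi_1$, covariance and the first bound in (5) give

$$\frac1T\int_0^T\big\|e^{\mp it\tilde H}\chi(\tilde H)\big\|_{(p)}^2\,dt\le C\big(1+\mathcal M_p(T)\big),\qquad\tau\big(|f(\tilde H)|^2\big)\le C\int|f|^2 .\tag{14}$$

The two signs are equivalent because $\|O^*\|_{(p)}=\|O\|_{(p)}$.

Define a finite positive measure $m$ on $\mathbb R^2$ by
$$\int f_1(x)f_2(y)\,dm=\sum_j\tau\big(\nabla_j\tilde H\,f_1(\tilde H)\,\nabla_j\tilde H\,f_2(\tilde H)\big).$$
Since $\nabla_j\tilde H$ is bounded, (14) shows that the marginals of $m$ have no atoms. For smooth $f$,

$$\sum_j\|\nabla_jf(\tilde H)\|_{(0)}^2=\int\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dm ,\tag{15}$$

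where the quotient means $|f'(x)|^2$ at $x=y$. For polynomials this is the Leibniz rule, and the general case follows by $C^1$ approximation.

Suppose that $\mathcal M_2$ is bounded along a sequence $T\to\infty$. Apply (15) to $f(x)=e^{-itx}\chi(x)$ and average over $t$. For $x\ne y$ the numerator tends to $\chi(x)^2+\chi(y)^2$. For $x=y\in I$ the quotient diverges. By Fatou's lemma, $m$ has no mass on the diagonal over $I$, and $(x-y)^{-2}dm$ is a finite measure on $(I\times\mathbb R)\cup(\mathbb R\times I)$.

By (15) and dominated convergence, smooth steps approximating $P_E$ with $E\in I$ then converge in $\|\cdot\|_{(2)}$. The same argument gives $\|P_E-P_{E'}\|_{(2)}\to0$ as $E'\to E$. This contradicts (13), so $\mathcal M_2(T)\to\infty$.

Suppose now that $\mathcal M_p(T)\le CT^\gamma$ for $T\ge1$, with $0\le\gamma<p/2-1$. Let $\vartheta$ be a smooth step rising from $0$ to $1$ on $[-1,1]$, and put
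$$f_r(x)=\vartheta\big(2^{r+1}(x-E)\big)-\vartheta\big(2^r(x-E)\big).$$
For $E$ near $E_c$ and $r\ge r_0$ we have $f_r=f_r\chi$. The Fourier transform of $f_r$ is bounded by $C_N2^{-r}(1+2^{-r}|t|)^{-N}$ for every $N$. Hence (14) gives
$$\|f_r(\tilde H)\|_{(p)}\le C2^{r\gamma/2},\qquad\|f_r(\tilde H)\|_{(0)}\le C2^{-r/2}.$$
By Hölder's inequality,
$$\|f_r(\tilde H)\|_{(2)}\le C\,2^{-r(p-2-2\gamma)/2p}.$$
The series $P_E=\vartheta(2^{r_0}(\tilde H-E))+\sum_{r\ge r_0}f_r(\tilde H)$ thus converges in $\|\cdot\|_{(2)}$, uniformly for $E$ near $E_c$. Each term is continuous in $E$ by (15). This contradicts (13) and completes the proof of (B).

For (C) we adapt the argument of Bols and Werner [15] to two particles. Fix the disorder, and let $H_s^+$ be the restriction of (11) to the half-plane. Put $r(X)=\min(x_2,y_2)+|x-y|_1$. For every $F\in C_c^\infty(I_0)$ and every $N$,

$$\|F(H_s^+)|X\rangle\|\le C_N(1+r(X))^{-N},\qquad|\langle Y|F(H_s^+)|X\rangle|\le C_N(1+d(X,Y))^{-N}.\tag{16}$$

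Indeed, $F$ can be uniformly approximated on the relevant spectra by polynomials of degree $n$, with error $O(n^{-N})$. Such a polynomial moves the electrons by at most $n$ steps, which gives the second bound. If $X$ is more than $n$ steps from the edge, we may replace $H_s^+$ in the polynomial by $H_s$. If $|x-y|_1>n+2$, we may replace it by $H_\perp^+$. Since $F(H_s)=0$ and $F(H_\perp^+)=0$, the first bound follows.

Take any compact interval $I\subset I_0$ with nonempty interior. Let $\vartheta_I$ be a smooth step from $0$ to $1$ whose derivative is supported in $I$, and define
$$\mathcal U_s=\exp\big(2\pi i\,\vartheta_I(H_s^+)\big).$$
Let $\Theta$ project onto $x_1+y_1\ge0$. The operator $\mathcal U_s-1$ satisfies (16). The matrix elements of $[\Theta,\mathcal U_s]$ are therefore absolutely summable, so this commutator is trace class. Consequently $\Theta\,\mathcal U_s\Theta$ is Fredholm on $\operatorname{Ran}\Theta$. By norm continuity its index does not depend on $s$.

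At $s=0$, the unitary is the identity on $\operatorname{Ran}R^\perp$. On $\operatorname{Ran}R$ it is built from the restriction of $H_0$ to $n_2\ge0$. Replacing $\Theta$ there by $1(n_1\ge0)$ changes $1+\Theta(\mathcal U_0-1)\Theta$ by a compact operator, again by (16). We can now use two more published facts.

(iii) For a gapped finite range Hamiltonian on $\ell^2(\mathbb Z^2;\mathbb C^N)$, this half-plane index equals, up to sign, the Chern number of the bulk gap projection [21].

(iv) If $\mathcal U$ is unitary, $[\Theta,\mathcal U]$ is trace class and the index is nonzero, then the absolutely continuous spectrum of $\mathcal U$ is the whole circle [22].

Thus $\mathcal U_1$ has absolutely continuous spectrum. If $H^+$ were purely singular on $I$, then $\mathcal U_1$ would be purely singular, because Lipschitz maps preserve null sets. So $\sigma_{ac}(H^+)$ meets every such $I$. Being closed, it contains $I_0$.

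Ballistic motion follows by the argument of Guarneri and Last [23]. For a normalized $\psi$ as in (C), choose a nonzero spectral component $\psi_1=1_S(H^+)\psi$ with bounded spectral density, where $S$ lies in a compact part of $I_0$. Choose $F\in C_c^\infty(I_0)$ equal to $1$ on $S$. Plancherel's theorem gives
$$\int|\langle X|\psi_1(t)\rangle|^2\,dt\le C\,\|F(H^+)|X\rangle\|^2 .$$
Let $1_\ell$ project onto $|x_1+y_1|\le\ell$, with $\ell\ge1$. Summing over $X$ and using (16), the time average of $\|1_\ell\psi_1(t)\|^2$ is at most $C\ell/T$. Since $\langle\psi_1(t)|\psi(t)\rangle=\|\psi_1\|^2$,
$$\|\psi_1\|\,\|(1-1_\ell)\psi(t)\|\ge\|\psi_1\|^2-\|1_\ell\psi_1(t)\| .$$
Taking $\ell=vT$ with small $v$ proves (C), with $w=\|\psi_1\|^2/4$.

It remains to prove (D). We adapt the fractional moment method [9,16], using (7) to control distant electrons. Let $G_\Lambda=(H_\Lambda-z)^{-1}$, with $\operatorname{Re}z\in J$ and $\eta=\operatorname{Im}z>0$. For resonant $Y$,
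$$R^\perp G_\Lambda|Y\rangle=-(H_{\Lambda,\perp}-z)^{-1}R^\perp KR\,G_\Lambda|Y\rangle .$$
Hence (7) gives, for every configuration $Z$,

$$|G_\Lambda(Z,Y)|\le C\sum_{Z_0\ \mathrm{resonant}}e^{-d(Z,Z_0)}\,|G_\Lambda(Z_0,Y)| .\tag{17}$$

For resonant $X\ne Y$ choose a site $u\in X\setminus Y$. The resolvent identity gives

$$G_\Lambda(X,Y)=-\langle X|G_\Lambda|\zeta\rangle,\qquad\zeta=N_uK\,G_{\Lambda\setminus u}|Y\rangle ,\tag{18}$$

and $\zeta$ does not depend on $V_u$. Moreover $\|\zeta\|\le2\sum_Z|G_{\Lambda\setminus u}(Z,Y)|$, where $Z$ runs over the configurations containing a neighbor of $u$. For such $Z$ and resonant $Z_0$ we have $d(Z,Z_0)\ge d(X,Z_0)/2-3$.

Put $\Gamma(X,Y)=\sup_\Lambda\mathbb E|G_\Lambda(X,Y)|^{1/2}$, which is at most $\eta^{-1/2}$. Applying (17) on $\Lambda\setminus u$ and summing over $Z$, and then using (5), we obtain

$$\mathbb E\|\zeta\|^{1/2}\le C\sum_{Z_0\ \mathrm{resonant}}e^{-d(X,Z_0)/8}\,\Gamma(Z_0,Y),\qquad\Gamma(X,Y)\le\frac C{\sqrt W}\,\mathbb E\|\zeta\|^{1/2}.\tag{19}$$

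Also $\Gamma(Y,Y)\le C/\sqrt W$. All these constants depend only on $\rho$. When $W$ exceeds a constant, iteration of (19) shows that $\Gamma(X,Y)$ and $\mathbb E\|\zeta\|^{1/2}$ are at most $Ce^{-d(X,Y)/16}$, uniformly in $z$.

We pass to second moments as in Ref. [24]. Since $\eta\|G_\Lambda^*|X\rangle\|^2=\operatorname{Im}G_\Lambda(X,X)$, (5) and (18) give
$$\eta\,\mathbb E_u|G_\Lambda(X,Y)|^2\le C\min(1,\|\zeta\|^2)\le C\|\zeta\|^{1/2}.$$
For $X=Y$ the left side is bounded by (5). Thus $\eta\,\mathbb E|G(X,Y)|^2$ decays exponentially in $d(X,Y)$, uniformly in $z$. By (17) this extends to nonresonant $X$.

By Plancherel's theorem with $\eta=1/T$,
$$\mathcal M_p(T)\le C\eta\int dE\;\mathbb E\sum_{Y\in\mathcal C_0}\sum_Xd(X,Y)^p\,|\langle X|\chi(H)G(E+i\eta)|Y\rangle|^2 .$$
The contribution of $E\in J$ is bounded, because the kernel of $\chi(H)$ decays faster than any power. For $E\notin J$, the operator $\chi(H)G$ is itself a smooth function of $H$, with derivatives of order $1/|E|$. This contribution is bounded as well, and so is $\mathcal M_p$.

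Finally, take $\chi=1$ on $[-0.04\,U,0.04\,U]$. The RAGE theorem and Fatou's lemma show that, almost surely, $\Pi_1|Y\rangle$ lies in the pure point subspace for every resonant $Y$. These vectors span $\operatorname{Ran}\Pi_1$, since $\|\Pi_1-R\|<1$. This proves (D).

The gap is explicit at one third of a flux quantum, $\varphi=2\pi/3$. There $\det(\lambda-M)=\lambda(\lambda-3)(\lambda-9)-\det M$, so $(3,9)$ is a gap of $M$. For $\delta=0$, the corresponding gap of $H_0$ runs from $\sqrt{4+\sqrt3}$ to $\sqrt7$. The conclusions of (B) and (C), with a narrower $I_0$, then hold whenever $W+640/U<1/8$. At fixed $W$, increasing $U$ and $\Delta$ together sends $l_1$ to zero while the pair stays delocalized.

The theorem establishes the central physical claim of Ref. [5], that the Coulomb interaction can delocalize two electrons in 2D, in the strict infinite volume sense. It does so for a different Hamiltonian and by a different mechanism. The pair is tightly bound and lies near the top of the two-electron spectrum. Its delocalization is of the quantum Hall type: in the bulk we obtain at least one critical energy, and we do not assert an interval of extended states as in 3D. We also do not show that the critical disorder is unique, and two electrons cannot decide the finite density problem raised by the experiments [3].

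The magnetic field is essential to the proof. At $\varphi=0$ the Hamiltonian is real and its Chern numbers vanish. Whether the zero field model of Ref. [5] has a true transition remains open.

---

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[2] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint (2026). This result is not used here.

[3] S. V. Kravchenko *et al.*, Phys. Rev. B **50**, 8039 (1994).

[4] D. L. Shepelyansky, Phys. Rev. Lett. **73**, 2607 (1994); Y. Imry, Europhys. Lett. **30**, 405 (1995).

[5] D. L. Shepelyansky, *3D Anderson transition for two electrons in 2D*, cond-mat/9902246.

[6] E. Cuevas, cond-mat/9808139.

[7] G. Benenti and D. L. Shepelyansky, cond-mat/0011461.

[8] J. Talamantes and M. Pollak, cond-mat/0009033; F. Stellin and G. Orso, arXiv:2007.10708.

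[9] M. Aizenman and S. Warzel, Commun. Math. Phys. **290**, 903 (2009); V. Chulaevsky and Y. Suhov, *ibid.* **289**, 701 (2009); M. Fauser and S. Warzel, arXiv:1402.5832.

[10] J. Vidal, B. Douçot, R. Mosseri and P. Butaud, Phys. Rev. Lett. **85**, 3906 (2000).

[11] M. Bello, C. E. Creffield and G. Platero, arXiv:1608.00162; G. Salerno, G. Palumbo, N. Goldman and M. Di Liberto, arXiv:1911.05057; A. Berti and I. Carusotto, arXiv:2109.05220.

[12] M. Ostmann, M. Marcuzzi, J. Minář and I. Lesanovsky, arXiv:1802.00379; F. Liu *et al.*, arXiv:2012.03946.

[13] J. Bellissard, A. van Elst and H. Schulz-Baldes, J. Math. Phys. **35**, 5373 (1994), Theorem 11 and Sec. 5; for several orbitals, E. Prodan, B. Leung and J. Bellissard, arXiv:1305.2425.

[14] F. Germinet, A. Klein and J. Schenker, Ann. Math. **166**, 215 (2007); G. Panati, C. Rojas-Molina and V. Rossi, arXiv:2604.27194.

[15] A. Bols and A. H. Werner, arXiv:2101.08603.

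[16] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); M. Aizenman, Rev. Math. Phys. **6**, 1163 (1994); M. Aizenman and S. Warzel, *Random Operators* (AMS, 2015).

[17] J.-M. Combes and P. D. Hislop, J. Funct. Anal. **124**, 149 (1994); M. Aizenman, A. Elgart, S. Naboko, J. Schenker and G. Stolz, Invent. Math. **163**, 343 (2006).

[18] W. G. Chambers, Phys. Rev. **140**, A135 (1965).

[19] S. Jitomirskaya and C. A. Marx, Commun. Math. Phys. **316**, 237 (2012); arXiv:1010.0751.

[20] I. Dana, Y. Avron and J. Zak, J. Phys. C **18**, L679 (1985); for arbitrary flux, E. Prodan and H. Schulz-Baldes, *Bulk and Boundary Invariants for Complex Topological Insulators* (Springer, 2016).

[21] J. Kellendonk, T. Richter and H. Schulz-Baldes, Rev. Math. Phys. **14**, 87 (2002); P. Elbau and G. M. Graf, Commun. Math. Phys. **229**, 415 (2002); E. Fonseca, J. Shapiro, A. Sheta, A. Wang and K. Yamakawa, Math. Phys. Anal. Geom. **23**, 29 (2020), Theorem 2.11.

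[22] J. Asch, O. Bourget and A. Joye, J. Math. Phys. **61**, 092104 (2020), Theorem 2.1.

[23] I. Guarneri, Europhys. Lett. **10**, 95 (1989); Y. Last, J. Funct. Anal. **142**, 406 (1996).

[24] G. M. Graf, J. Stat. Phys. **75**, 337 (1994).
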